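\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\La}{\Lambda}
\newcommand{\te}{\theta}\newcommand{\e}{\varepsilon}\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\io}{\mathrm i}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\sd}{\mathsf d}\newcommand{\sh}{\mathsf h}\newcommand{\sk}{\mathsf k}
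\newcommand{\BMS}{\mathrm{BMS}}\newcommand{\BR}{\mathrm{BR}}
\newcommand{\Lip}{\operatorname{Lip}}\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title[A criterion for Haar local mixing]{A criterion for Haar local mixing\\ of transverse subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Edwards, Lee and Oh deduced Haar local mixing for $\te$-transverse subgroups from a hypothesis of Bowen-Margulis-Sullivan (BMS) local mixing. We prove both kinds of mixing from moment conditions. Let $r=\dim A_\te$. For $r\le3$, local mixing with normalization $t^{(r-1)/2}$ holds if and only if the BMS measure of the underlying one-dimensional flow is finite, the direction is its drift, and the transverse variance is finite. For $r\ge4$ these conditions are necessary, and they become sufficient when a moment of order $(r-1)/2$ is added. This exponent cannot be lowered; in particular, finiteness of the BMS measure does not imply local mixing in higher rank. As an application, Haar local mixing holds for every torsion-free Zariski dense relatively Anosov subgroup, in every interior direction of the limit cone.
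\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In rank one, mixing in infinite volume is governed by a simple criterion. If the Bowen-Margulis-Sullivan (BMS) measure of a Zariski dense discrete subgroup is finite, then it is mixing \cite{Bab2}, and the suitably normalized Haar correlations converge \cite{Ro}.

For transverse subgroups in higher rank, Edwards-Lee-Oh \cite[Theorem 1.1]{ELO1} proved the second implication: BMS local mixing implies Haar local mixing. Their hypothesis has been verified for Anosov subgroups and for some representations of Fuchsian groups with cusps, each time through a coding built for the class in question. The purpose of this paper is to supply the first implication for arbitrary transverse subgroups, and to determine what it requires.

\subsection*{The setting}
We mostly use the notation of \cite{ELO1}. Let $G$ be a connected semisimple real algebraic group and $\te$ a nonempty subset of the set $\Pi$ of simple roots. Throughout, $\Ga<G$ denotes a torsion-free Zariski dense $\te$-transverse subgroup. Put
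$$V=\mathfrak a_\te,\qquad r=\dim V,\qquad q=\frac{r-1}2,$$
and write $\mu=\mu_\te:G\to V$ for the partial Cartan projection. The elements $a_w=\exp w$, $w\in V$, act on the manifold $\cM=\Ga\backslash\widetilde\cM$, where $\widetilde\cM\subset G/M_\te$ is the domain of discontinuity of \cite{DMS,BLW}.

Let $\psi\in V^*$ be $(\Ga,\te)$-proper, which means that $\ell(\ga):=\psi(\mu(\ga))\to+\infty$ as $\ga\to\infty$ in $\Ga$. Let $\nu$ and $\nu_\io$ be $(\Ga,\psi)$- and $(\Ga,\psi\circ\io)$-Patterson-Sullivan (PS) measures. They define the BMS measure $m^{\BMS}$ and the Burger-Roblin measures $m^{\BR},m^{\BR_*}$ on $\cM$. They also define a BMS measure $m_\psi$ on the flow space $\Omega_\psi=\Ga\backslash(\La_\te^{(2)}\times\R)$, and $m^{\BMS}$ is the product of $m_\psi$ with Lebesgue measure on $\ker\psi$ \cite{KOW,KO}.

Fix $u\in V$ with $\psi(u)=1$. For $t>0$ and $v\in\ker\psi$, we always write
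$$w=tu+\sqrt t\,v.$$
Given positive functions $\Psi$ on $(0,\infty)$ and $J$ on $\ker\psi$, \emph{BMS local mixing} and \emph{Haar local mixing} with the pair $(\Psi,J)$ are the statements that, for all $v\in\ker\psi$ and $f_1,f_2\in C_c(\cM)$, as $t\to\infty$,
\begin{align}
\Psi(t)\int_\cM f_1(xa_w)f_2(x)\,dm^{\BMS}(x)&\to J(v)\,m^{\BMS}(f_1)\,m^{\BMS}(f_2),\label{bms}\\
\Psi(t)e^{(2\rho_\te-\psi)(w)}\int_\cM f_1(xa_w)f_2(x)\,dx&\to J(v)\,m^{\BR}(f_1)\,m^{\BR_*}(f_2),\label{haar}
\end{align}
respectively. Here $dx$ is Haar measure.

\subsection*{The criterion}
Our conditions are expressed through Poincar\'e series.

\begin{Def}
A subset $\cE\subset\Ga$ is a \emph{straight generating set} if there is $C_0$ such that every $\ga\in\Ga$ admits a sequence $e=g_0,\dots,g_n=\ga$ with $g_{i-1}^{-1}g_i\in\cE$ and
$$\|\mu(g_i^{-1}g_k)-\mu(g_i^{-1}g_j)-\mu(g_j^{-1}g_k)\|\le C_0\qquad(i\le j\le k).$$
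A seminorm $N$ on $V$ has a \emph{finite moment of order $p\ge 0$} if, for some straight generating set $\cE$,
$$\sum_{\ga\in\cE}\bigl(1+N(\mu(\ga))\bigr)^pe^{-\ell(\ga)}<\infty .$$
The \emph{drift} of $\psi$ is the following limit, when it exists:
$$\lim_{T\to\infty}\ \frac{\sum_{\ell(\ga)\le T}e^{-\ell(\ga)}\mu(\ga)}{\sum_{\ell(\ga)\le T}e^{-\ell(\ga)}\ell(\ga)}\in V.$$
\end{Def}

For an Anosov subgroup, $\cE$ can be taken finite. For a relatively Anosov subgroup, one adds translates of the cusp subgroups. Consider the following conditions.
\begin{itemize}
\item[(M1)] The measure $m_\psi$ is finite.
\item[(M2)] The drift of $\psi$ exists and equals $u$.
\item[(M3)] The seminorm $N_u(z)=\|z-\psi(z)u\|$ has a finite moment of order $2$.
\item[(M4)] The seminorm $|\psi|$ has a finite moment of order $(r-1)/2$.
\end{itemize}
If $r\le3$, then (M4) follows from (M1). If $r=1$, then all four conditions reduce to (M1). See Lemma \ref{kac}.

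\begin{theorem}[Local mixing]\label{main}
Assume {\rm(M1)--(M4)}. Then there are $\kappa>0$ and a positive definite quadratic form $Q$ on $\ker\psi$ such that BMS and Haar local mixing hold with
$$\Psi(t)=t^{(r-1)/2},\qquad J(v)=\kappa e^{-Q(v)}.$$
The convergence in \eqref{bms} and \eqref{haar} is uniform over all $v\in\ker\psi$.
\end{theorem}

\begin{theorem}[Necessity]\label{nec}
If BMS or Haar local mixing holds with $\Psi(t)=t^{(r-1)/2}$ and some positive $J$, then {\rm(M1)}, {\rm(M2)} and {\rm(M3)} hold.
\end{theorem}

\begin{corollary}
Let $r\le3$ and $\Psi(t)=t^{(r-1)/2}$. Then BMS local mixing with some $J$, Haar local mixing with some $J$, and the conjunction of {\rm(M1)--(M3)} are equivalent. When they hold, $J$ is Gaussian.
\end{corollary}

Kim-Oh \cite{KO} and Blayac-Canary-Zhu-Zimmer \cite{BCZZ} showed that a finite $m_\psi$ is mixing. By analogy with rank one, one might expect (M1) alone to give local mixing along the drift, with some normalization $\Psi$. This is false, and the exponent in (M4) is optimal.

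\begin{theorem}[Sharpness]\label{sharp}
Let $r\ge4$ and $1\le p<(r-1)/2$. There exist a torsion-free Zariski dense $\Pi$-transverse subgroup $\Ga<\SL_2(\R)^r$, a vector $u$ in the interior of its limit cone, and a proper form $\psi$ tangent to its growth indicator at $u$, with the following properties. Conditions {\rm(M1)--(M3)} hold and $|\psi|$ has a finite moment of order $p$, but neither \eqref{bms} nor \eqref{haar} holds at $v=0$, for any $\Psi$ and any $J(0)>0$.
\end{theorem}

\subsection*{Applications}
Let $\mathcal L_\te$ and $\psi_\Ga^\te$ denote the limit cone and the growth indicator of $\Ga$.

\begin{theorem}[Relatively Anosov subgroups]\label{rel}
Let $\Ga$ be relatively $\te$-Anosov, let $u\in\operatorname{int}\mathcal L_\te$, and let $\psi$ be tangent to $\psi_\Ga^\te$ at $u$. Rescale $u$ so that $\psi(u)=1$. Then $\psi$ is proper, both PS measures exist, and {\rm(M1)--(M4)} hold. In particular, for $f_1,f_2\in C_c(\cM)$, uniformly in $v\in\ker\psi$,
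$$t^{\frac{r-1}2}e^{(2\rho_\te-\psi)(w)}\int_\cM f_1(xa_w)f_2(x)\,dx\to\kappa e^{-Q(v)}m^{\BR}(f_1)m^{\BR_*}(f_2).$$
\end{theorem}

The return volume asymptotics of \cite[Corollary 1.2]{ELO1} and the counting theorems of \cite{ELO2} therefore become unconditional for these groups. For example:

\begin{corollary}\label{count}
If $\Ga$ is relatively $\te$-Anosov, then there are $c,\delta>0$ such that $\#\{\ga\in\Ga:\|\mu_\te(\ga)\|<T\}\sim ce^{\delta T}$, where $\|\cdot\|$ is the Euclidean norm on $V$.
\end{corollary}

For Anosov subgroups, BMS local mixing is due to Sambarino \cite{Sam} and Chow-Sarkar \cite{CS}, after work of Thirion \cite{Th}; see also \cite[Appendix A]{ELO1}. In the presence of cusps, the closest result is that of Kim-Oh-Pan \cite{KOP}. They treat relatively Borel Anosov representations of finitely generated Fuchsian groups that satisfy a root-balance condition, and they obtain Corollary \ref{count} for those groups. Theorem \ref{rel} places no restriction on $\te$, on the abstract group, or on its cusps. Counting with a linear form in place of the norm is due to Canary-Zhang-Zhu-Zimmer \cite{CZZZ}.

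Our results are qualitative, and do not recover the error terms of \cite{KOP,BLW}. For $r\ge4$ we show that the exponent in (M4) is optimal, but we do not claim that (M4) is necessary for each individual group.

\subsection*{Proof strategy and organization}
We code the group rather than the flow. Section \ref{s.ren} constructs a free semigroup $S\subset\Ga$ such that, outside a negligible set, every $\ga\in\Ga$ factors uniquely as a beginning, a word in $S$, and an end. This uses only the convergence action and the contraction of flags. The construction is modeled on the nice sets of Rivera-Letelier \cite{RL} and on the irreducible decompositions of Campanino-Ioffe-Velenik \cite{CIV}. Our moment conditions are related to the excursion series used by Pit-Schapira \cite{PS} and Wen \cite{Wen} to study finiteness of BMS measures.

Section \ref{s.op} proves a renewal theorem for the Cartan projections of $S$. For independent increments, such theorems go back to Stam \cite{St}, who assumed a moment of order $\max\{2,(r-1)/2\}$; Markov versions appear in \cite{Bab1,GH}. Since we allow infinite variance along the drift, we avoid the local limit theorem. Long words are handled by Fourier analysis with a smooth cutoff in the word length, and short words by a self-improving inequality.

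Section \ref{s.mix} deduces equidistribution of Cartan projections and then local mixing, reversing the passage from mixing to counting in \cite{Ro,ELO2}. It treats BMS and Haar measure together, so the transfer theorem of \cite{ELO1} is not needed. It also proves Theorem \ref{nec}, by an eigenvalue estimate in the spirit of \cite{Go}. Sections \ref{s.rel} and \ref{s.ex} prove Theorems \ref{rel} and \ref{sharp}.

\section{Transverse subgroups and Patterson-Sullivan measures}

Let $\Theta=\te\cup\io\te$ and let $\mu_\Pi$ be the full Cartan projection. Transversality means that
$$\mathsf m(\ga):=\min_{\alpha\in\Theta}\alpha(\mu_\Pi(\ga))\to\infty\quad\text{as }\ga\to\infty,$$
and that distinct points of $\La:=\La_\Theta$ are in general position. The set $\La$ is perfect and $\Ga$-minimal. It projects homeomorphically onto $\La_\te$ and $\La_{\io\te}$, and we identify the three sets. Every nonempty closed invariant subset of $\F_\te$ or $\F_{\io\te}$ contains $\La$ \cite{Ben,KOW}.

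Let $\sigma:G\times\F_\te\to V$ be the Iwasawa cocycle. A probability measure $\nu_1$ on $\F_\te$ is $(\Ga,\psi_1)$-conformal if $\nu_1(\ga E)=\int_Ee^{-\psi_1\sigma(\ga,\xi)}d\nu_1(\xi)$ for all $\ga\in\Ga$ and Borel $E$. It is a PS measure if it is also supported on $\La$. Write $\delta_\psi$ for the abscissa of convergence of $\sum e^{-s\ell(\ga)}$, and call $\psi$ \emph{divergent} if $\sum e^{-\ell(\ga)}=\infty$. We use the following known facts.
\begin{itemize}
\item[(F1)] If $\delta_\psi=1$ and $\psi$ is divergent, then $\nu$ and $\nu_\io$ exist and are unique, and $\Ga$ acts ergodically on $(\La^2,\nu\otimes\nu_\io)$ \cite[Theorem 1.4]{CZZ1}. If $m_\psi$ is finite, then its flow is conservative, so $\psi$ is divergent \cite[Theorem 10.2]{KOW}.
\item[(F2)] Put $\lambda(g)=\lim\mu(g^n)/n$. If $S\subset G$ is a Zariski dense semigroup, then the vectors $\lambda(ss')-\lambda(s)-\lambda(s')$, $s,s'\in S$, generate a dense subgroup of $V$ (Benoist; see \cite[Theorem 7.4]{BQ}).
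\end{itemize}

\subsection*{Hopf coordinates}
Identify $G/M_\te$ with $\F_\te^{(2)}\times V$, so that $g(\xi,\eta,b)=(g\xi,g\eta,b+\sigma(g,\xi))$ and $a_w$ adds $w$ to $b$. The domain $\widetilde\cM$ consists of the triples $(\xi,\eta,b)$ such that
\begin{equation}\label{dom}
(\xi,\zeta)\in\F_\te^{(2)}\quad\text{or}\quad(\zeta,\eta)\in\F_\te^{(2)}\qquad\text{for every }\zeta\in\La.
\end{equation}
It is open, contains $\La_\te^{(2)}\times V$, and $\Ga$ acts properly on it \cite[Section 3]{ELO1}.

The Gromov product is $\cG(ge^+,ge^-)=\sigma(g,e^+)+\io\sigma_{\io\te}(g,e^-)$, where $(e^+,e^-)$ is the standard pair of opposite flags. Let $\psi_1,\psi_2\in V^*$, let $\nu_1$ be $(\Ga,\psi_1)$-conformal on $\F_\te$, and let $\nu_2$ be $(\Ga,\psi_2\circ\io)$-conformal on $\F_{\io\te}$. The measure
\begin{equation}\label{gbms}
e^{\psi_1(b)+\psi_2(\cG(\xi,\eta)-b)}\,d\nu_1(\xi)\,d\nu_2(\eta)\,db
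\end{equation}
descends to a measure $m_{\nu_1,\nu_2}$ on $\cM$. The $K$-invariant measures $m_\te,m_{\io\te}$ correspond to $\psi_1=\psi_2=2\rho_\te$, and
$$m^{\BMS}=m_{\nu,\nu_\io},\quad m^{\BR}=m_{m_\te,\nu_\io},\quad m^{\BR_*}=m_{\nu,m_{\io\te}},\quad dx=dm_{m_\te,m_{\io\te}}.$$
The measure $m_\psi$ is induced by $e^{\psi\cG(\xi,\eta)}d\nu\,d\nu_\io\,ds$ on $\La_\te^{(2)}\times\R$, where $\ga$ adds $\psi\sigma(\ga,\xi)$ to $s$.

\subsection*{A metric on $\Ga\cup\La$}
For $\alpha\in\Theta$, let $\varrho_\alpha$ be the Tits representation, whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. Use a Euclidean norm for which $\varrho_\alpha(K)$ is orthogonal and $\varrho_\alpha(A)$ is symmetric \cite{BQ}. Then $\|\varrho_\alpha(g)\|=e^{\chi_\alpha\mu_\Pi(g)}$, and the second singular value is smaller by the factor $e^{-\alpha\mu_\Pi(g)}$. The forms $\chi_\alpha$, $\alpha\in\te$, are a basis of $V^*$.

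For $\alpha\in\te$, flags $\xi\in\F_\te$ and $\eta\in\F_{\io\te}$ determine a line and a hyperplane in $\varrho_\alpha$. If $v_\xi$ is a unit vector on the line and $n_\eta$ a unit normal to the hyperplane, then
$$\chi_\alpha\sigma(g,\xi)=\log\|\varrho_\alpha(g)v_\xi\|,\qquad\chi_\alpha\cG(\xi,\eta)=-\log|\langle v_\xi,n_\eta\rangle|.$$
The flags are in general position exactly when all these inner products are nonzero. The same holds with $\io\te$ in place of $\te$.

Identify $\ga\in\Ga$ with the tuple $(\varrho_\alpha(\ga)\varrho_\alpha(\ga)^*/\|\varrho_\alpha(\ga)\|^2)_{\alpha\in\Theta}$, and $\xi\in\La$ with $(v_\xi v_\xi^*)_{\alpha\in\Theta}$. This is injective because $\Ga$ is regular and torsion-free. The operator norms make $X=\Ga\cup\La$ a compact metric space $(X,\sd)$ in which the points of $\Ga$ are isolated. The group $\Ga$ acts on $X$ by sending $x_\alpha$ to the normalization of $\varrho_\alpha(\ga)x_\alpha\varrho_\alpha(\ga)^*$. The cocycle extends to $\Ga\times X$ by
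$$\chi_\alpha\sigma(\ga,x)=\tfrac12\log\|\varrho_\alpha(\ga)x_\alpha\varrho_\alpha(\ga)^*\|\qquad(\alpha\in\te),$$
and $\sigma(\ga,g)=\mu(\ga g)-\mu(g)$ for $g\in\Ga$. The next lemma is a form of standard estimates; compare \cite{CZZ1,BCZZ}.

\begin{lemma}\label{con}
\begin{enumerate}
\item For each $\e>0$ there is $C_\e$ such that, if $x,y\in X$ are at distance at least $\e$ from $\ga^{-1}$, then
\begin{align*}
\sd(\ga x,\ga)&\le C_\e e^{-\mathsf m(\ga)},&\sd(\ga x,\ga y)&\le C_\e e^{-\mathsf m(\ga)}\sd(x,y),\\
\|\sigma(\ga,x)-\mu(\ga)\|&\le C_\e,&\|\sigma(\ga,x)-\sigma(\ga,y)\|&\le C_\e\sd(x,y).
\end{align*}
\item If $g_n,h_n\in\Ga$ and $g_n^{-1},h_n$ tend to the same point of $\La$, then $\|\mu(g_nh_n)-\mu(g_n)-\mu(h_n)\|\to\infty$.
\item Suppose that $\ga_n\to\xi\in\La$, $\ga_n^{-1}\to\eta\in\La$, and $\xi'_n\to\xi'$ in $\F_\te$ with $(\xi',\eta)\in\F_\te^{(2)}$. Then $\ga_n\xi_n'\to\xi$ and $\sigma(\ga_n,\xi_n')-\mu(\ga_n)\to-\cG(\xi',\eta)$. The same holds for $\io\te$.
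\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\alpha$. The Cartan decomposition gives
$$g:=\varrho_\alpha(\ga)/\|\varrho_\alpha(\ga)\|=vn^*+E,\qquad E^*v=0,\qquad\|E\|\le e^{-\mathsf m(\ga)},$$
with unit vectors $v,n$. If $\ga\to\xi$ and $\ga^{-1}\to\eta$, then $v\to v_\xi$ and $n\to n_\eta$ up to sign. This proves (3). It also proves (2), since a flag is not in general position with itself.

In (1), we may discard finitely many $\ga$. For $\eta\in\La$ and $x\in X\smallsetminus\{\eta\}$, we have $\langle n_\eta,x_\alpha n_\eta\rangle>0$: either $x_\alpha$ is positive definite, or $x$ is a limit point in general position with $\eta$. By compactness, $\langle n,x_\alpha n\rangle\ge c_\e>0$ whenever $\sd(x,\ga^{-1})\ge\e$. Now
$$gx_\alpha g^*=\langle n,x_\alpha n\rangle vv^*+E'(x_\alpha),$$
where $E'$ is linear of norm at most $3e^{-\mathsf m(\ga)}$. Moreover $c_\e\le\langle n,x_\alpha n\rangle\le\|gx_\alpha g^*\|\le1$. Taking the logarithm of the norm gives the estimates for $\sigma$. Dividing by $\langle n,x_\alpha n\rangle$ and then normalizing gives the other two.
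\end{proof}

Replacing $(\te,\psi,\ga)$ by $(\io\te,\psi\circ\io,\ga^{-1})$ leaves $X$ and $\ell(\ga)$ unchanged. We refer to this as \emph{time reversal}.

\section{The renewal structure and moments}\label{s.ren}

The only PS measure used in this section is $\nu$. A \emph{box} is a pair $O=(O^-,O^+)$ of disjoint open subsets of $X$ which both meet $\La$.

\subsection*{Construction of the semigroup}
Fix a box $O$. By Lemma \ref{con}(1), each $\ga\ne e$ fixes at most two points of $\La$. Since $\La$ is perfect, we can choose $\xi^\pm\in O^\pm\cap\La$ such that $\xi^+$ has trivial stabilizer. Let $\e=\sd(\xi^+,\xi^-)/10$, and let $B^\pm(R)$ be the open ball of radius $R$ about $\xi^\pm$.

Choose a finite symmetric set $F_0\ni e$ outside which $C_\e e^{-\mathsf m(\ga)}\le\min\{\e,1/100\}$ and $\ell(\ga)$ is large. Call $\ga$ \emph{forward} if
$$\ga\notin F_0,\qquad\sd(\ga^{-1},\xi^+)\ge2\e,\qquad\sd(\ga,\xi^-)\ge2\e.$$
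If $F_0$ is large enough, a forward element $\ga$ is $\frac1{100}$-Lipschitz on $B^+(\e)$ and satisfies $\psi\sigma(\ga,\cdot)\ge1$ there. The time-reversed statements hold for $\ga^{-1}$ on $B^-(\e)$. Choose $\rho<\e/10$ so small that $B^\pm(4\rho)\subset O^\pm$, that $4\rho C_\e\|\psi\|<1$ together with its time-reversed version, and that $\ga B^+(4\rho)\cap B^+(4\rho)=\emptyset$ for $\ga\in F_0\smallsetminus\{e\}$. Then:
\begin{equation}\label{dich}
\parbox{.82\textwidth}{if $\ga\ne e$ and $\ga B^\pm(4\rho)$ meets $B^\pm(4\rho)$ for both signs, then exactly one of $\ga,\ga^{-1}$ is forward. If it is $\ga$, then $\ga^{\pm1}\in B^\pm(2\e)$.}
\end{equation}
Indeed, $\ga\notin F_0$, and $\ga^{-1}$ is at distance at least $5\e$ from $\xi^+$ or from $\xi^-$. By Lemma \ref{con}(1), $\ga\in B^+(2\e)$ in the first case and $\ga\in B^-(2\e)$ in the second. So $\ga$, respectively $\ga^{-1}$, is forward. The same lemma gives the last assertion, which shows that the two cases exclude each other.

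Let $S_0$ be the set of forward $\ga$ with $\ga^{\pm1}B^\pm(4\rho)\subset B^\pm(4\rho)$ for both signs. A product $\ga$ of two elements of $S_0$ satisfies these inclusions and $\psi\sigma(\ga,\xi^+)\ge2$. Hence $\ga\neq e$, and $\ga^{-1}$ is not forward by the cocycle identity. So $S_0$ is a semigroup, by \eqref{dich}.

A \emph{chain} is a finite sequence of distinct elements $s_i\in S_0\cup\{e\}$ such that consecutive sets $s_iB^+(\rho)$ meet. Let $W^+$ be the union of the sets $s_iB^+(\rho)$ over all chains containing $e$. Define $W^-$ by time reversal. Finally, let
$$S=\{\ga\text{ forward}:\ \ga W^+\cap W^+\ne\emptyset,\ \ga^{-1}W^-\cap W^-\ne\emptyset\},\qquad S_e=S\cup\{e\}.$$

\begin{lemma}\label{nice}
We have $B^\pm(\rho)\subset W^\pm\subset B^\pm(2\rho)$. The set $S$ is a semigroup, and $s^{\pm1}W^\pm\subset W^\pm$ for $s\in S$. If $\ga W^\pm$ meets $W^\pm$ for both signs, then $\ga\in S_e\cup S^{-1}$.
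\end{lemma}

\begin{proof}
Call $\psi\sigma(s,\xi^+)$ the height of $s$. Let $s\in S_0\cup\{e\}$, and let $\ga$ be forward with $\ga\xi^+\in B^+(4\rho)$. Then the height of $s\ga$ exceeds that of $s$ by at least $1-4\rho C_\e\|\psi\|>0$.

We claim that if $s$ has minimal height in a chain, then all sets of the chain lie in $sB^+(2\rho)$. We use induction on the length. Removing $s$ leaves at most two chains. Let $s'$ have minimal height in one of them, so that its sets lie in $s'B^+(2\rho)$, and put $\ga=s^{-1}s'\ne e$. Then $\ga B^+(2\rho)$ meets $B^+(\rho)$. Also $\ga$ sends $s'^{-1}\xi^-$ to $s^{-1}\xi^-$, and both points lie in $B^-(4\rho)$. So \eqref{dich} applies.

If $\ga^{-1}$ were forward, then $\ga^{-1}\xi^+\in B^+(4\rho)$, and $s=s'\ga^{-1}$ would be higher than $s'$. Hence $\ga$ is forward. Thus $\ga B^+(2\rho)$ has diameter less than $\rho$ and lies in $B^+(2\rho)$. This proves the claim. Since $e$ has the least height, $W^+\subset B^+(2\rho)$, and likewise for $W^-$.

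By the Lipschitz bounds, $S\subset S_0$. For $s\in S$, the set $sW^+$ is a union of sets joined by chains, because $S_0$ is a semigroup. It meets $W^+$, so it is contained in $W^+$. The same argument applies to $W^-$. It follows that $S$ is a semigroup, and the last assertion follows from \eqref{dich}.
\end{proof}

Define
\begin{gather*}
\cA=S\smallsetminus SS,\qquad\cB=\{b\in\Ga:b^{-1}\in W^-\smallsetminus S^{-1}W^-\},\\
\cD=\Ga\cap(W^+\smallsetminus SW^+).
\end{gather*}
For a box $O$, let $Z(O)$ be the set of $\ga\in\Ga$ which cannot be written as $gh$ with $g^{-1}\in O^-$ and $h\in O^+$. Put $\cR=Z(W^-,W^+)$. By Lemma \ref{con}(1),
\begin{equation}\label{add}
\sigma(g,x)=\mu(g)+O(1)\qquad\text{if }g^{-1}\in B^-(2\e),\ x\in B^+(2\e).
\end{equation}
In particular, $\mu$ is additive up to $O(1)$ at each cut of a word $bs_1\cdots s_nd$ with $b\in\cB$, $s_i\in S$, $d\in\cD$. Also $\ell(s)\ge n-O(1)$ if $s$ is a product of $n$ elements of $S$.

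\begin{lemma}\label{dec}
\begin{enumerate}
\item The sets $aW^+$, $a\in\cA$, are disjoint, and $S$ is freely generated by $\cA$. The sets $bW^+$, $b\in\cB$, are disjoint.
\item Every $\ga\in\Ga\smallsetminus\cR$ is uniquely of the form $bsd$ with $b\in\cB$, $s\in S_e$, $d\in\cD$, and no such product lies in $\cR$.
\item There is a finite set $F$ with $\Ga=FS_eF$. Moreover, $S$ is Zariski dense.
\item We have $\sum_{s\in\cA^n}e^{-\ell(s)}\ll1$, $\sum_{b\in\cB}e^{-\ell(b)}<\infty$, and $\delta_\psi\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $aW^+$ meets $a'W^+$. The element $a^{-1}a'$ sends $a'^{-1}\xi^-\in W^-$ to $a^{-1}\xi^-\in W^-$. By Lemma \ref{nice} it lies in $S_e\cup S^{-1}$, which forces $a=a'$. The argument for $\cB$ is the same, with the points $b'^{-1},b^{-1}\in W^-$. The number of factors of a given $s\in S$ is bounded, so $\cA$ generates $S$. Disjointness gives freeness.

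(2) Let $\ga=gh$ with $g^{-1}\in W^-$ and $h\in W^+$. Removing factors in $S$ from the right of $g$ gives $g=bs_1$, and similarly $h=s_2d$, with $s_1,s_2\in S_e$. Both processes stop, by \eqref{add} and because $\ell$ is bounded below. If $\ga=gh=g'h'$ are two such splittings, then $g^{-1}g'$ sends $g'^{-1}$ to $g^{-1}$ and $h'$ to $h$. So it lies in $S_e\cup S^{-1}$. If $bsd=b's'd'$, apply this to the splittings after $b$ and $b'$ to get $b=b'$, and to those before $d$ and $d'$ to get $d=d'$.

(3) By minimality and compactness, there is a finite symmetric $F$ such that $F\cdot B^+(\rho)=F\cdot B^-(\rho)=X$. Let $\ga_n\to\xi\in\La$ and $\ga_n^{-1}\to\eta$. Choose $f,f'\in F$ with $f\xi\in B^+(\rho)$ and $f'^{-1}\eta\in B^-(\rho)$. By Lemma \ref{con}(1), $f\ga_nf'\in S$ for large $n$. So $\Ga\smallsetminus FSF$ is finite, and we enlarge $F$. The Zariski closure of $S$ is a group, and finitely many two-sided translates of it cover $G$. Hence it equals $G$.

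(4) By \eqref{add}, $\nu(gW^+)\asymp e^{-\ell(g)}$ for $g\in S\cup\cB$. The two sums are therefore bounded by (1). The bound $\delta_\psi\le1$ follows from (3), since $\ell\ge n-O(1)$ on $\cA^n$.
\end{proof}

\begin{lemma}\label{avoid}
\begin{enumerate}
\item For every box $O$, we have $\sum_{\ga\in Z(O)}e^{-\ell(\ga)}<\infty$.
\item There is a box $O'$ with $\cA\cup\cB\cup\cD\cup\cR\subset Z(O')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Carry out the construction inside $O$. For $\ga\in Z(O)$, choose $f\in F$ with $(\ga f)^{-1}\in W^-$, and write $\ga f=bs$ with $b\in\cB$, $s\in S_e$. Since $b^{-1}\in O^-$, we have $sf^{-1}\notin O^+$. But $\sd(sf^{-1},s\xi^+)\to0$ as $s\to\infty$ in $S$, by Lemma \ref{con}(1), and $s\xi^+\in B^+(2\rho)$. So $s$ lies in a finite set, and Lemma \ref{dec}(4) applies.

(2) Take $O'^\pm=B^\pm(\rho')$ with $\rho'<\rho/2$ so small that the elements of $\Ga$ in these balls lie outside $F_0$ and satisfy $C_\e e^{-\mathsf m}<\rho/2$. Let $\ga=gh$ with $g^{-1}\in O'^-$ and $h\in O'^+$. Clearly $\ga\notin\cR$. Moreover $\sd(\ga,g)<\rho/2$ and $\sd(\ga^{-1},h^{-1})<\rho/2$.

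If $\ga\in\cA\cup\cD$, then $\ga\in B^+(2\e)$. Hence $g$ is forward and $g^{-1}\xi^-\in W^-$. Symmetrically, if $\ga\in\cA\cup\cB$, then $h$ is forward and $h\xi^+\in W^+$.

If $\ga\in\cD$, then $g$ sends $h\in W^+$ to $\ga\in W^+$. So $g\in S$ and $\ga\in SW^+$, a contradiction. The case $\ga\in\cB$ is symmetric. If $\ga\in\cA$, then $g(h\xi^+)=\ga\xi^+\in W^+$ and $h^{-1}(g^{-1}\xi^-)=\ga^{-1}\xi^-\in W^-$. So $g,h\in S$, again a contradiction.
\end{proof}

\subsection*{Moments}
We now show that the moment conditions can be read on $\cA$.

\begin{proposition}\label{mom}
Let $N$ be a seminorm, $p\ge0$, and $\omega=(1+N\circ\mu)^p$. Then the following are equivalent:
\begin{enumerate}
\item $\omega e^{-\ell}$ is summable over some straight generating set;
\item $\omega e^{-\ell}$ is summable over $Z(O)$ for every box $O$;
\item $\omega e^{-\ell}$ is summable over $\cA$.
\end{enumerate}
If $e^{\beta\|\mu\|-\ell}$ is summable over a straight generating set for some $\beta>0$, then it is summable over $\cA$ for some smaller $\beta>0$.
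\end{proposition}

\begin{proof}
Lemma \ref{avoid}(2) gives (2)$\Rightarrow$(3). The set $\cA\cup F$ is a straight generating set by Lemma \ref{dec}(3) and \eqref{add}, so (3)$\Rightarrow$(1).

Let $\cE$ be a straight generating set and $O$ a box. For each $\ga$, fix a sequence $g_0,\dots,g_n$ as in the definition. Deleting loops, we may assume that its terms are distinct. We claim that there is a box $O_1$ such that $g_i^{-1}g_j\in Z(O_1)$ whenever $\ga\in Z(O)$ and $i\le j$.

Suppose not, and fix $\eta^\pm\in O^\pm\cap\La$. Shrinking boxes give a sequence of elements $\ga=ghk\in Z(O)$, with $g=g_i$ and $h=g_i^{-1}g_j=h'h''$, along which $h'^{-1}\to\eta^-$ and $h''\to\eta^+$. By Lemma \ref{con}(1), $\sd(h,h')\to0$ and $\sd(h^{-1},h''^{-1})\to0$. By straightness and Lemma \ref{con}(2), $\sd(g^{-1},h)$ and $\sd(h^{-1},k)$ are eventually bounded below. Lemma \ref{con}(1) then gives $(gh')^{-1}\to\eta^-$ and $h''k\to\eta^+$. This contradicts $\ga\in Z(O)$ and proves the claim.

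Put $\ga_i=g_{i-1}^{-1}g_i$. Cutting $\ga\in Z(O)$ on both sides of $k$ factors $\ga_i$ leaves $k+1$ pieces in $Z(O_1)$, and each cut changes $\ell$ by $O(1)$. By Lemma \ref{avoid}(1), there is $C$ such that, for all $k\ge0$ and $\phi_1,\dots,\phi_k:\cE\to[0,\infty)$,
\begin{equation}\label{cut}
\sum_{\ga\in Z(O)}e^{-\ell(\ga)}\sum_{i_1<\dots<i_k}\prod_{j=1}^k\phi_j(\ga_{i_j})\le C^{k+1}\prod_{j=1}^k\sum_\cE\phi_je^{-\ell}.
\end{equation}
For $\ga\neq e$, we have $1+N(\mu(\ga))\le\sum x_i$, where $x_i=N(\mu(\ga_i))+C_1$ for a fixed $C_1\geq1$. With $k=\lceil p\rceil$,
$$\Bigl(\sum x_i\Bigr)^p\le n^k\sum x_i^p\ll\sum_{|I|\le k+1}\ \sum_{i\in I}x_i^p,$$
where $I$ ranges over subsets of $\{1,\dots,n\}$. So \eqref{cut} gives (1)$\Rightarrow$(2).

For the last assertion, take $N=\|\cdot\|$ and expand $e^{\beta\sum x_i}=\sum_I\prod_{i\in I}(e^{\beta x_i}-1)$. Then \eqref{cut} bounds the sum over $Z(O)$ by a geometric series, which converges for small $\beta$.
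\end{proof}

\section{Transfer operators and the renewal theorem}\label{s.op}

Assume in this section that $\psi$ is divergent, so that $\delta_\psi=1$. Let $Y$ be the closure of $W^+$. For $\zeta\in V^*$, define an operator on $\Lip(Y)$ by
$$L_\zeta f(x)=\sum_{a\in\cA}e^{(i\zeta-\psi)\sigma(a,x)}f(ax).$$
The functions $\sigma(s,\cdot)$, $s\in S$, are uniformly Lipschitz on $Y$. By Lemma \ref{dec}(4), $L_\zeta$ is norm continuous in $\zeta$, and
$$\|L_\zeta^nf\|_\infty\ll\|f\|_\infty,\qquad\Lip(L^n_\zeta f)\ll100^{-n}\Lip(f)+(1+\|\zeta\|)\|f\|_\infty.$$
So $L_\zeta$ is power bounded, with essential spectral radius less than $1$ by the Ionescu Tulcea-Marinescu theorem \cite{HH}. Each $s\in S$ has a unique fixed point $x_s\in Y$, and $\sigma(s,x_s)=\lambda(s)$ by \eqref{add} applied to the powers of $s$.

\begin{lemma}\label{spec}
There are a positive $\sh\in\Lip(Y)$ and a finite measure $\pi$ on $Y$ with $\pi(\sh)=1$ such that $L_0^nf\to\pi(f)\sh$ exponentially fast in operator norm. For $\zeta\ne0$, the spectral radius of $L_\zeta$ is less than $1$.
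\end{lemma}

\begin{proof}
By divergence and Lemma \ref{dec}(3), $\sum_n\|L_0^n1\|_\infty=\infty$. Submultiplicativity gives $\|L_0^n1\|_\infty\ge1$ for all $n$, so $L_0^n1\asymp1$ by \eqref{add}. A limit of Ces\`aro averages is then a positive Lipschitz function $\sh$ with $L_0\sh=\sh$.

Suppose $L_\zeta(f\sh)=zf\sh$ with $|z|=1$ and $f\ne0$. Let $|f|$ be maximal at $x$. Equality in the triangle inequality gives
$$e^{i\zeta\sigma(s,x)}f(sx)=z^nf(x)\qquad(s\in\cA^n).$$
So the closed set on which $|f|$ is maximal is $S$-invariant, and it contains every $x_s$. Taking $x=x_s$ gives $e^{i\zeta\lambda(s)}=z^n$. By (F2), $\zeta=0$, and then $z=1$. Since every such $f$ is nonzero at $x_s$, the eigenspace is a line. The lemma follows, with $\pi$ a measure by positivity.
\end{proof}

For a function $\phi$ on $\cA\times Y$, put
$$\E[\phi]=\int_Y\sum_a\phi(a,x)e^{-\psi\sigma(a,x)}\sh(ax)\,d\pi(x).$$
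This is the law of one step $x\mapsto ax$ of a stationary ergodic Markov chain with invariant measure $\sh\pi$. The probability of a word $s\in\cA^n$ is comparable to $e^{-\ell(s)}$.

\begin{lemma}\label{kac}
\begin{enumerate}
\item The measure $m_\psi$ is finite if and only if $\sum_{\cA}\ell e^{-\ell}<\infty$, that is, if and only if $|\psi|$ has a finite first moment.
\item If $\sum_\cA\|\mu\|e^{-\ell}<\infty$, then the drift exists and equals $\E[\sigma]/\tau$, where $\tau=\E[\psi\sigma]\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\int_{W^+}\sh\,d\nu=\int_{W^+}L_0\sh\,d\nu=\sum_a\int_{aW^+}\sh\,d\nu$. So the sets $aW^+$ cover $W^+$ up to a $\nu$-null set. By time reversal, the sets $a^{-1}W^-$ cover $W^-$ up to a $\nu_\io$-null set.

For $(\xi,\eta)\in\La^2$, consider the elements $g$ with $g^{-1}\xi\in W^+$ and $g^{-1}\eta\in W^-$. By (F1), such elements exist almost everywhere. By Lemma \ref{nice} and the previous paragraph, they almost surely form a sequence $(g_n)_{n\in\mathbb Z}$ with $g_n^{-1}g_{n+1}\in\cA$. The last coordinate of $g_n^{-1}(\xi,\eta,s)$ drops by at least $1$ at each step. Hence
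$$\bigcup_{a\in\cA}\{(a\xi,\eta,s):\xi\in W^+\cap\La,\ \eta\in W^-\cap\La,\ 0\le s<\psi\sigma(a,\xi)\}$$
is a measurable fundamental domain for $\Omega_\psi$. Its measure is comparable to $\sum_\cA(1+|\ell|)e^{-\ell}$.

(2) Put $u'=\E[\sigma]/\tau$. The $L^1$ ergodic theorem gives
$$\sum_{s\in\cA^n}e^{-\ell(s)}\|\mu(s)-n\tau u'\|=o(n).$$
Since $\Ga=FS_eF$ and $\ell\ge n-O(1)$ on $\cA^n$, we obtain $\sum_{\ell\le T}e^{-\ell}\|\mu-\ell u'\|=o(T^2)$. The words of length at most $T/(2\tau)$ show that $\sum_{\ell\le T}\ell e^{-\ell}\gg T^2$.
\end{proof}

An operator $L_0+E$ with $E$ small has a simple eigenvalue near $1$, and the rest of its spectrum lies in a fixed smaller disc. This eigenvalue is
\begin{equation}\label{pert}
1+\pi(E\sh)+\pi(ERE\sh)+O(\|E\|^3),\qquad Rf=\sum_{n\ge0}\bigl(L_0^nf-\pi(f)\sh\bigr).
\end{equation}
Denote it by $\sk(\zeta)$ for $L_\zeta$. Write $\zeta=\beta\psi+y$, with $\beta\in\R$ and $y\in u^\perp=\{y\in V^*:y(u)=0\}$.

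\begin{lemma}\label{exp}
Assume {\rm(M1)--(M3)}. There is a positive definite quadratic form $D$ on $u^\perp$ such that, as $\zeta\to0$,
$$\log\sk(\zeta)=i\tau\beta-\tfrac12D(y)+o(|\beta|+\|y\|^2).$$
\end{lemma}

\begin{proof}
By Proposition \ref{mom} and Lemma \ref{kac}, $(|\ell|+N_u(\mu)^2)e^{-\ell}$ is summable over $\cA$, and $\E[y\sigma]=0$ for $y\in u^\perp$. Consider
$$e^{i\zeta\sigma}-1-i\beta\psi\sigma-iy\sigma+\tfrac12(y\sigma)^2,\qquad\sigma=\sigma(a,\cdot).$$
Its Lipschitz norm is $o(|\beta|+\|y\|^2)$ for each fixed $a$. It is also
$$O\bigl((|\beta|+\|y\|^2)(1+|\ell(a)|+N_u(\mu(a))^2)\bigr)$$
uniformly in $a$. By dominated convergence, $L_\zeta$ has the corresponding expansion in operator norm. Then \eqref{pert} gives the formula, with
$$D(y)=\E[(y\sigma)^2]+2\E[y\sigma(a,x)g(ax)]=\E\bigl[(y\sigma(a,x)+g(ax)-g(x))^2\bigr].$$
Here $g\sh=R\bigl(\sum_ay\sigma(a,\cdot)e^{-\psi\sigma(a,\cdot)}\sh(a\,\cdot)\bigr)$. The second equality holds by stationarity, because $g(x)$ is the conditional expectation of $y\sigma(a,x)+g(ax)$ given $x$.

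If $D(y)=0$, then $y\sigma(a,x)=g(x)-g(ax)$ for all $a\in\cA$ and $x\in\operatorname{supp}\pi$. This support is closed and $S$-invariant, so it contains every $x_s$. Hence $y(\lambda(s))=0$ for $s\in S$, and $y=0$ by (F2).
\end{proof}

For $w\in V$, let $U(w)=\sum e^{-\ell(s)}$, the sum being over $s\in S_e$ with $\|\mu(s)-w\|\le1$.

\begin{proposition}[Renewal theorem]\label{ren}
Assume {\rm(M1)--(M4)}. Then $U(w)\ll(1+|\psi(w)|)^{-q}$ on $V$. There are $\kappa_0>0$ and a positive definite quadratic form $Q$ on $\ker\psi$ such that, for $x\in Y$ and $\Phi\in C_c(Y\times V)$,
$$t^q\sum_{s\in S_e}e^{-\psi\sigma(s,x)}\Phi(sx,\sigma(s,x)-w)\to\kappa_0e^{-Q(v)}\sh(x)\int\Phi\,d\pi\,dz$$
as $t\to\infty$, uniformly in $v\in\ker\psi$.
\end{proposition}

\begin{proof}
\textbf{Long words.} Let $0\le\chi\in C_c^\infty(0,\infty)$, and give the words of length $n$ the additional weight $\chi(n/t)$. First take $\Phi(x,z)=\phi(x)f(z)$, where $\phi$ is Lipschitz and $f(z)=\int\hat f(\zeta)e^{i\zeta(z)}d\zeta$ is integrable with $\hat f\in C_c(V^*)$. The weighted sum equals
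\begin{equation}\label{fou}
\int\hat f(\zeta)\,e^{-i\beta t-i\sqrt t\,y(v)}\sum_n\chi(n/t)L_\zeta^n\phi(x)\,d\zeta .
\end{equation}
By Lemma \ref{spec}, up to an exponentially small error we may restrict $\zeta$ to a small neighborhood of $0$ and replace $L_\zeta^n$ by $\sk(\zeta)^n\Pi_\zeta$. Here $\Pi_\zeta$ is the eigenprojection, which is continuous in $\zeta$.

The function $\tilde\chi(z)=\int\chi(\xi)e^{\xi z}d\xi$ decays faster than any power of $|z|$ on $\operatorname{Re}z\le0$. Poisson summation gives
$$\sum_n\chi(n/t)\sk(\zeta)^n=t\sum_{k\in\mathbb Z}\tilde\chi\bigl(t(\log\sk(\zeta)+2\pi ik)\bigr).$$
By Lemma \ref{exp}, $|\log\sk(\zeta)|\gg|\beta|+\|y\|^2$. So this sum is $O_M\bigl(t(1+t|\beta|+t\|y\|^2)^{-M}\bigr)$ for every $M$.

Substitute $(\beta/t,y/\sqrt t)$ for $(\beta,y)$; the Jacobian is $t^{-1-q}$. By dominated convergence, $t^q$ times \eqref{fou} converges, uniformly in $v$, to a fixed positive multiple of
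$$\hat f(0)\sh(x)\pi(\phi)\iint e^{-i\beta-iy(v)}\,\tilde\chi\bigl(i\tau\beta-\tfrac12D(y)\bigr)\,d\beta\,dy .$$
By Fourier inversion, the integral in $\beta$ is $\frac{2\pi}\tau\chi(1/\tau)e^{-iy(v)-D(y)/(2\tau)}$. The integral in $y$ is then a Gaussian in $v$. Thus the limit is $\chi(1/\tau)$ times the one in the statement.

The weighted sums are positive measures. The usual approximation argument \cite[Theorem 10.7]{Br}, applied along sequences $(t,v)$ for which $e^{-Q(v)}$ converges, extends the result to all $\Phi\in C_c(Y\times V)$.

\textbf{Short words.} Let $U_\e(w)$ be the part of $U(w)$ coming from words of length at most $\e t$. For large $t$, no word of length greater than $2t$ contributes to $U(w)$. Choosing $\chi=1$ on $[\e,2]$, we get
\begin{equation}\label{long}
U(w)-U_\e(w)\ll_\e t^{-q}\qquad\text{for large }t.
\end{equation}
Put
$$A(T)=\sup_{\psi(w)\le T}(1+|\psi(w)|)^qU(w),\qquad\epsilon(M)=\sum_{a\in\cA,\ \ell(a)>M}\ell(a)^{\max\{1,q\}}e^{-\ell(a)}.$$
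Then $A(T)$ is finite by properness, and $\epsilon(M)\to0$ as $M\to\infty$ by (M1) and (M4). The constants $C$ below do not depend on $M$.

Let $M$ be large and $\e\le1/(8M)$. A word $s=a_1\cdots a_n$ satisfies $\ell(s)\le\sum(\ell(a_i)+C)$. If it contributes to $U_\e(w)$ and $t$ is large, it follows that $\sum_{i:\ell(a_i)>M}\ell(a_i)\ge t/4$. Cutting $s$ on both sides of such a letter, we obtain
$$t\,U_\e(w)\le C\sum_{a\in\cA,\ \ell(a)>M}\ell(a)e^{-\ell(a)}\,U_2(w-\mu(a)).$$
Here $U_2(w')=\sum e^{-\ell(s')-\ell(s'')}$, summed over $s',s''\in S_e$ with $\|\mu(s')+\mu(s'')-w'\|\le C$.

Let $t'=\psi(w')\le t-M$. If $t'<-C$, then $U_2(w')=0$. Otherwise, one of $s',s''$ has $\ell\le t'/2+C$. By Lemma \ref{dec}(4), the total weight of such words is $O(1+|t'|)$. Given that word, the Cartan projection of the other lies in a union of $O(1)$ unit balls whose centers have $\psi$-value in $[t'/2-C,t'+C]$. Since $t'+C\le t$,
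$$U_2(w')\le CA(t)(1+|t'|)^{1-q}.$$
For $M<\ell(a)\le t+C$, we have
$$\ell(a)\,(1+|t-\ell(a)|)^{1-q}\le Ct^{1-q}\ell(a)^{\max\{1,q\}}.$$
This is clear if $q\le1$ or $\ell(a)\le t/2$. In the remaining case, the left side is at most $\ell(a)\ll t^{1-q}\ell(a)^q$. Therefore, for large $t$,
\begin{equation}\label{short}
(1+t)^qU_\e(w)\le C\epsilon(M)A(t).
\end{equation}

Fix $M$ with $C\epsilon(M)\le\frac12$. Then \eqref{long} and \eqref{short} give $A(T)\le O(1)+\frac12A(T)$, so $A$ is bounded. This is the first assertion. Letting $M\to\infty$ in \eqref{short} now gives
$$\lim_{\e\to0}\ \limsup_{t\to\infty}\ \sup_v\ t^qU_\e(w)=0 .$$
Together with the first step, this proves the second assertion.
\end{proof}

\section{Equidistribution and local mixing}\label{s.mix}

For $R>0$, put $\cN_R(w)=\sum_{\|\mu(\ga)-w\|\le R}e^{-\ell(\ga)}$, the sum being over $\ga\in\Ga$.

\begin{theorem}\label{equi}
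Assume {\rm(M1)--(M4)}. Then $\cN_R(w)\ll_R(1+|\psi(w)|)^{-q}$ on $V$. There is $\kappa>0$ such that, for $\Phi\in C_c(X\times X\times V)$,
$$t^q\sum_{\ga\in\Ga}e^{-\ell(\ga)}\Phi(\ga,\ga^{-1},\mu(\ga)-w)\to\kappa e^{-Q(v)}\int\Phi\,d\nu\,d\nu_\io\,dz$$
as $t\to\infty$, uniformly in $v\in\ker\psi$.
\end{theorem}

\begin{proof}
By (F1), $\psi$ is divergent. The first assertion follows from Proposition \ref{ren} and $\Ga=FS_eF$. For the second, it suffices to take $\Phi=\phi_1\otimes\phi_2\otimes f$ with $\phi_2$ Lipschitz.

Fix $k$ and put $\cD_k=\cA^k\cD$. By Lemma \ref{avoid}(2) and Proposition \ref{mom}, $(1+|\ell|)^qe^{-\ell}$ is summable over $\cB$, over $\cD_k$, and over
$$\Ga\smallsetminus\cB S_e\cD_k=\cR\cup\bigcup_{n<k}\cB\cA^n\cD.$$
So the last set contributes $o(t^{-q})$ to the sum.

Let $\ga=bsd$ with $b\in\cB$, $s\in S_e$, $d\in\cD_k$. Then
$$\mu(\ga)=\sigma(b,sd)+\sigma(s,d)+\mu(d),\qquad\sd(\ga^{-1},d^{-1}\xi^-)\ll100^{-k}.$$
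Replace $\phi_2(\ga^{-1})$ by $\phi_2(d^{-1}\xi^-)$. This changes the normalized sum by $O(100^{-k})$. For fixed $b,d$, Proposition \ref{ren} then applies with $x=d$.

We may sum the resulting limits over $(b,d)$. Indeed, if $\ell(b)+\ell(d)\le t/2$, then the sum over $s$ is $O(e^{-\ell(b)-\ell(d)}t^{-q})$. The other pairs have total weight $o(t^{-q})$, and $U$ is bounded. We obtain the limit $\kappa_0e^{-Q(v)}\varpi_1(\phi_1)\varpi_{2,k}(\phi_2)\int f$, where
\begin{align*}
\varpi_1(\phi)&=\sum_{b\in\cB}\int\phi(bx)e^{-\psi\sigma(b,x)}d\pi(x),\\
\varpi_{2,k}(\phi)&=\sum_{d\in\cD_k}e^{-\ell(d)}\sh(d)\phi(d^{-1}\xi^-).
\end{align*}
Since $L_0\sh=\sh$, the mass of $\varpi_{2,k}$ is positive and independent of $k$. Let $\varpi_2$ be a weak limit point as $k\to\infty$. We have proved the theorem with $\kappa_0\varpi_1\otimes\varpi_2$ in place of $\kappa\nu\otimes\nu_\io$.

Each fixed $\ga$ eventually contributes nothing, so $\varpi_1$ and $\varpi_2$ are supported on $\La$. For $g\in\Ga$, substitute $g\ga$ for $\ga$ in the sum and use $\mu(g\ga)=\mu(\ga)+\sigma(g,\ga)$. Translation invariance of $dz$ gives
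$$\varpi_1(\phi)=\int e^{-\psi\sigma(g,\xi)}\phi(g\xi)\,d\varpi_1(\xi).$$
So $\varpi_1$ is a multiple of $\nu$, by (F1). Substituting $\ga g^{-1}$ shows in the same way that $\varpi_2$ is a multiple of $\nu_\io$.
\end{proof}

\subsection*{From orbits to correlations}
The next lemma needs no moment assumption. Let $\nu_1,\nu_2$ be as in \eqref{gbms}. Every $f_j\in C_c(\cM)$ has the form $\sum_\ga F_j\circ\ga$ with $F_j\in C_c(\widetilde\cM)$. We extend $F_j$ by zero to a continuous function on $\F_\te\times\F_{\io\te}\times V$. Unfolding and substituting $\xi=\ga\xi'$ gives
\begin{equation}\label{unf}
e^{(\psi_1-\psi)(w)}\int_\cM f_1(xa_w)f_2(x)\,dm_{\nu_1,\nu_2}(x)=e^{-\psi(w)}\sum_{\ga\in\Ga}I_\ga(w),
\end{equation}
where, with $b'=b+w-\sigma(\ga,\xi')$,
$$I_\ga(w)=\int F_1(\xi',\ga^{-1}\eta,b')F_2(\ga\xi',\eta,b)\,e^{\psi_1(b')+\psi_2(\cG(\ga\xi',\eta)-b)}\,d\nu_1(\xi')\,d\nu_2(\eta)\,db.$$
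For $(\xi_0,\eta_0,z)\in\La\times\La\times V$, put $b'=b-z+\cG(\xi',\eta_0)$ and define
$$H(\xi_0,\eta_0,z)=\int F_1(\xi',\eta_0,b')F_2(\xi_0,\eta,b)\,e^{\psi_1(b')+\psi_2(\cG(\xi_0,\eta)-b)}\,d\nu_1(\xi')\,d\nu_2(\eta)\,db .$$
The integrand is zero unless both pairs of flags are in general position. The function $H$ is continuous and compactly supported. Extend it to an element of $C_c(X\times X\times V)$.

\begin{lemma}\label{corr}
There is $R$ such that, for large $\psi(w)$, we have $I_\ga(w)=0$ unless $\|\mu(\ga)-w\|\le R$. Moreover,
$$\sup_{\ga\in\Ga}\bigl|I_\ga(w)-H(\ga,\ga^{-1},\mu(\ga)-w)\bigr|\to0\qquad\text{as }\psi(w)\to+\infty.$$
\end{lemma}

\begin{proof}
Let $\psi(w_n)\to+\infty$ and $\ga_nx_n'=x_na_{w_n}$, where $x_n\to(\xi,\eta,b)$ and $x'_n\to(\xi',\eta',b')$ in $\widetilde\cM$. Write $\xi_n,\xi_n'$ for the first coordinates. Then
$$w_n=\sigma(\ga_n,\xi_n')+O(1)=-\sigma(\ga_n^{-1},\xi_n)+O(1).$$
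So $\ga_n\to\infty$, and we may assume that $\ga_n\to\xi_0$ and $\ga_n^{-1}\to\eta_0$.

Suppose $(\eta_0,\eta')\in\F_\te^{(2)}$. Lemma \ref{con}(3) gives $\eta=\xi_0$, so $(\xi,\xi_0)\in\F^{(2)}_\te$. Applying the same lemma to $\ga_n^{-1}$ gives $w_n=-\mu(\ga_n^{-1})+O(1)$. This contradicts $\psi(w_n)\to+\infty$. By \eqref{dom}, we must therefore have $(\xi',\eta_0)\in\F_\te^{(2)}$. Lemma \ref{con}(3) then gives $\xi=\xi_0$ and $w_n=\mu(\ga_n)+O(1)$. In particular $(\xi_0,\eta)\in\F_\te^{(2)}$. This proves the first assertion.

For the second, it is enough to show that $I_{\ga_n}(w_n)\to H(\xi_0,\eta_0,z)$ whenever $\psi(w_n)\to+\infty$, $\ga_n\to\xi_0$, $\ga_n^{-1}\to\eta_0$ and $\mu(\ga_n)-w_n\to z$. The integrands are uniformly bounded, with $b$ in a fixed compact set. If $(\xi',\eta_0)$ and $(\xi_0,\eta)$ are both in general position, they converge by Lemma \ref{con}(3). Otherwise they are eventually zero by the previous paragraph, and the integrand of $H$ is zero as well. Dominated convergence completes the proof.
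\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $e^{-\psi(w)}=e^{-\ell(\ga)}e^{\psi(\mu(\ga)-w)}$ in \eqref{unf}. By Lemma \ref{corr} and Theorem \ref{equi}, $t^q$ times \eqref{unf} converges, uniformly in $v$, to
$$\kappa e^{-Q(v)}\int e^{\psi(z)}H(\xi_0,\eta_0,z)\,d\nu(\xi_0)\,d\nu_\io(\eta_0)\,dz.$$
Use $b'$ in place of $z=b+\cG(\xi',\eta_0)-b'$ as a variable. By \eqref{gbms}, the integral factors as $m_{\nu_1,\nu_\io}(f_1)\,m_{\nu,\nu_2}(f_2)$. The choice $(\nu_1,\nu_2)=(\nu,\nu_\io)$ gives \eqref{bms}, and the choice $(m_\te,m_{\io\te})$ gives \eqref{haar}.
\end{proof}

\subsection*{Necessity of the conditions}

\begin{proof}[Proof of Theorem \ref{nec}]
By Lemma \ref{corr}, the expression \eqref{unf} is $O(\cN_R(w))$. So either hypothesis gives $\liminf_tt^q\cN_R(w)>0$ for every $v$. Integrate over $T\le t\le2T$ and $\|v\|\le1$, noting that $dw=t^q\,dt\,dv$. Fatou's lemma and Lemma \ref{dec}(3) give, for large $T$,
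\begin{equation}\label{low}
\sum_{s\in S:\ \ell(s)\le3T,\ N_u(\mu(s))\le2\sqrt T}e^{-\ell(s)}\gg T .
\end{equation}
In particular $\psi$ is divergent, so Lemmas \ref{spec} and \ref{kac} apply.

For $y\in u^\perp$, put $\phi_{T,y}=e^{-\psi\sigma/T+iy\sigma/\sqrt T}$. Let $L_{T,y}$ be $L_0$ with the additional weight $\phi_{T,y}$, and let $\sk_{T,y}$ be its eigenvalue near $1$. Since $\psi\sigma\ge1$, we have $|\sk_{T,y}|\le e^{-1/T}$. Choose $\hat f\in C_c(u^\perp)$ such that $f(z)=\int\hat f(y)e^{iy(z)}dy$ is nonnegative on $V$ and at least $1$ where $N_u(z)\le3$. By \eqref{low}, for $x\in Y$,
$$T\ll\int\hat f(y)\sum_nL_{T,y}^n1(x)\,dy\ll1+\int\frac{|\hat f(y)|}{|1-\sk_{T,y}|}\,dy.$$
Since $T|1-\sk_{T,y}|\gg1$, dominated convergence shows that
\begin{equation}\label{good}
\liminf_{T\to\infty}T|1-\sk_{T,y}|<\infty
\end{equation}
for a set of $y$ of positive measure. Such a set spans $u^\perp$.

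Fix such a $y$ and write $\phi=\phi_{T,y}$. Each $\phi(a,\cdot)$ is $O(T^{-1/2})$-Lipschitz, so $\|L_{T,y}-L_0\|\ll\E|1-\phi|+T^{-1/2}$. By \eqref{pert},
\begin{equation}\label{keig}
1-\sk_{T,y}=\E[1-\phi]+O\bigl((\E|1-\phi|)^2+T^{-1}\bigr).
\end{equation}
Given $\e>0$, split $\cA$ into a finite set and a set of probability less than $\e$. On the second set, use the Cauchy-Schwarz inequality and $|1-\phi|^2\le2\operatorname{Re}(1-\phi)$. This gives
$$(\E|1-\phi|)^2\le4\e\,\E\operatorname{Re}(1-\phi)+O_\e(T^{-1}).$$
For small $\e$, we get $\E\operatorname{Re}(1-\phi)\le2|1-\sk_{T,y}|+O(T^{-1})$. Now $T\operatorname{Re}(1-\phi)$ is nonnegative and converges pointwise to $\psi\sigma+\frac12(y\sigma)^2$. By \eqref{good} and Fatou's lemma,
$$\E[\psi\sigma]<\infty,\qquad\E[(y\sigma)^2]<\infty.$$
Then \eqref{keig} becomes $1-\sk_{T,y}=-iT^{-1/2}\E[y\sigma]+O(T^{-1})$, and \eqref{good} forces $\E[y\sigma]=0$.

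These conclusions hold for a spanning set of $y$. So Proposition \ref{mom} gives (M3), and Lemma \ref{kac} gives (M1) and (M2).
\end{proof}

\section{Relatively Anosov subgroups}\label{s.rel}

Let $\Ga$ be relatively $\te$-Anosov, so that it acts on $\La$ as a geometrically finite convergence group. Canary-Zhang-Zimmer \cite[Sections 1 and 10]{CZZ2} proved the following. If $\delta_\psi$ is finite, then the Poincar\'e series diverges at $\delta_\psi$, the form $\psi$ is positive on $\mathcal L_\te\smallsetminus\{0\}$, and every maximal parabolic subgroup has critical exponent strictly less than $\delta_\psi$.

We also use an immediate consequence of the definition of the growth indicator:
\begin{equation}\label{gi}
\sum_{\ga\in\Ga}e^{-\varphi(\mu(\ga))}<\infty\quad\Longrightarrow\quad\psi_\Ga^\te\le\varphi\qquad(\varphi\in V^*).
\end{equation}

\begin{proof}[Proof of Theorem \ref{rel}]
A $(\Ga,\psi)$-PS measure $\nu$ exists because $\psi$ is tangent at an interior vector (\cite[Theorem 8.4]{Qu}, \cite[Proposition 5.12]{KOW}). This is the only use of $u\in\operatorname{int}\mathcal L_\te$.

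\textbf{Properness and divergence.} Suppose that $\ell(\ga_n)$ is bounded above, with $\ga_n\to\xi\in\La$ and $\ga_n^{-1}\to\eta$. Choose two disjoint closed balls in $\La\smallsetminus\{\eta\}$. Along a subsequence, one of them, say $B$, satisfies $\xi\notin\ga_nB$. By Lemma \ref{con}(1), $\nu(\ga_nB)\gg1$, while $\ga_nB$ lies in shrinking punctured neighborhoods of $\xi$. This is impossible, so $\psi$ is proper.

Lemma \ref{dec}(4) gives $\delta_\psi\le1$. Equality holds by \eqref{gi}, since $\psi_\Ga^\te(u)=\psi(u)=1$. So $\psi$ is divergent, and $\nu_\io$ exists by (F1).

\textbf{A straight generating set.} By \cite{Ya,Bow}, $\Ga$ acts properly on a proper geodesic hyperbolic space with boundary $\La$. It preserves a locally finite family of disjoint open horoballs, and acts cocompactly on their complement. Fix a point $o$ in this complement.

On a geodesic from $o$ to $\ga o$, choose points $o=z_0,\dots,z_n=\ga o$, in order and outside the horoballs. We can arrange that consecutive points are at distance at most $1$ or lie on the boundary of one horoball. Choose $g_i\in\Ga$ with $g_io$ boundedly close to $z_i$, and with $g_0=e$, $g_n=\ga$. Only finitely many horoballs come close to $o$. Hence the elements $g_{i-1}^{-1}g_i$ lie in a fixed set $\cE$ which is the union of a finite set and finitely many cosets of maximal parabolic subgroups.

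For $i\le j\le k$, the Gromov product of $g_j^{-1}g_io$ and $g_j^{-1}g_ko$ at $o$ is uniformly bounded. Convergence to a point of $\La$ has the same meaning in the hyperbolic space and in $X$, since both are determined by the convergence action on $\La$. So a sequence of such pairs $(g_j^{-1}g_i,g_j^{-1}g_k)$ cannot converge to a point of the diagonal of $\La^2$. By Lemma \ref{con}(1) and compactness, $\cE$ is a straight generating set.

By the results of \cite{CZZ2} recalled above, $e^{\beta\|\mu\|-\ell}$ is summable over $\cE$ for some $\beta>0$. Proposition \ref{mom} and Lemma \ref{kac} now give (M1), (M3), (M4), and the existence of the drift $u'$.

\textbf{The drift equals $u$.} This is a form of the strict concavity of $\psi_\Ga^\te$ proved in \cite{KOZ,RW}; we include a short argument. If $u'\ne u$, choose $\varphi\in V^*$ with $\varphi(u')>0>\varphi(u)$. By the last assertion of Proposition \ref{mom}, the operator with weights $e^{-(\psi+\e\varphi)\sigma}$ depends analytically on small $\e$. By \eqref{pert}, its spectral radius is $1-\e\tau\varphi(u')+O(\e^2)$, which is less than $1$ for small $\e>0$. So $e^{-(\psi+\e\varphi)\mu}$ is summable over $S$, and hence over $\Ga$. Then \eqref{gi} gives $\psi_\Ga^\te(u)\le1+\e\varphi(u)<1$, a contradiction.
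\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Let $\delta$ be the maximum of $\psi_\Ga^\te$ on the unit sphere, attained at $u_\Ga$. The form $\psi=\delta\langle u_\Ga,\cdot\rangle$ is tangent at $u_\Ga$ and admits a PS measure \cite[Sections 1 and 2]{ELO2}. So the preceding proof applies with $u=u_\Ga/\delta$. By Theorem \ref{main}, BMS local mixing holds with $\Psi(t)=t^q$. The normalized correlations are bounded uniformly in $t\ge1$ and $v$: use Theorem \ref{main} for large $t$ and the Cauchy-Schwarz inequality for bounded $t$. Under these two hypotheses, \cite[Theorem 1.4]{ELO2} states that the counting function is asymptotic to a positive multiple of $T^qe^{\delta T}/\Psi(T)$.
\end{proof}

\section{Finite BMS measure without local mixing}\label{s.ex}

We prove Theorem \ref{sharp}. The group will have rare families of long generators, so that at certain times a single excursion outweighs all the other orbits.

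Let $G=\SL_2(\R)^r$. Identify $V$ with $\R^r$ by $\mu(g)=(2\log\|g_k\|)_k$. Put $u_0=(1,\dots,1)$, let $\psi_0$ be the mean of the coordinates, and write $\ell_0=\psi_0\circ\mu$ and $N(z)=\|z-\psi_0(z)u_0\|$. Fix $p'$ with $p<p'<q$; note that $p'>1$.

\subsection*{The generators}
For $x,y\in[0,2]$ and $t>0$, let $h(x,y,t)\in\SL_2(\R)$ represent the map $z\mapsto x-e^{-t}/(z-y)$. It sends the exterior of the disc of radius $e^{-t/2}$ about $y$ into the disc of the same radius about $x$. Its inverse is $\pm h(y,x,t)$.

For $j\ge0$ we will choose an integer $n_j$ and a large $t_j$, increasing in $j$, such that
\begin{equation}\label{space}
4^{-j}/(2rn_j)\ge e^{-t_j/4}.
\end{equation}
Take $2rn_j$ equally spaced points of $[4^{-j},2\cdot4^{-j}]$, including the endpoints, and group them in pairs $(x,y)$. This gives elements $h_{j,k,i}=h(x,y,t_j)$, indexed by $1\le k\le n_j$ and $i\in\mathbb Z/r\mathbb Z$. For $j=0$, take $n_0=1$, and vary the $r$ parameters $t$ in $[t_0,t_0+1]$ so that the translation lengths are distinct. The \emph{letters of level $j$} are the elements
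$$(h_{j,k,i+1},\dots,h_{j,k,i+r})\in G$$
and their inverses. Let $\Delta_j$ be the group they generate, and put
$$\Ga_j=\langle\Delta_0,\dots,\Delta_{j-1}\rangle,\qquad\Ga=\bigcup_j\Ga_j.$$
These groups are invariant under cyclic permutation of the factors of $G$.

By \eqref{space}, distinct centers with parameters $t,t'$ are at distance at least $e^{-\min\{t,t'\}/4}$, which is much larger than the two radii. So ping-pong applies in each coordinate, and $\Ga$ is free. The lower left entries of two matrices satisfy
$$c(gg')=c(g)c(g')\bigl(g'(\infty)-g^{-1}(\infty)\bigr).$$
By induction, a nontrivial reduced word has $|c|\ge1$ in each coordinate. Its norm is comparable to $|c|$, since $g^{\pm1}(\infty)$ are bounded. Hence, for a reduced concatenation $\ga\ga'$, in each coordinate,
\begin{equation}\label{junc}
\mu(\ga\ga')=\mu(\ga)+\mu(\ga')+2\log|y-x'|+O(1).
\end{equation}
Here $y$ is the second center of the last letter of $\ga$, and $x'$ is the first center of the first letter of $\ga'$. A letter of level $j$ has $\mu=t_ju_0+O(1)$. Adding it at either end of a word increases each coordinate by at least $t_j/2-O(1)\ge1$. In particular, there is an absolute constant $C_2$ such that
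\begin{equation}\label{gap}
\ell_0(\ga)\ge t_j-C_2\qquad\text{for }\ga\in\Ga\smallsetminus\Ga_j.
\end{equation}

It follows that $\Ga$ is discrete and $\Pi$-regular, and that each $\Ga_j$ is Borel Anosov. To see antipodality, consider a sequence of distinct words. After passing to a subsequence, either it converges to an infinite reduced word, or its terms begin with a fixed word $g$ followed by letters of level tending to infinity. In each coordinate, the limit point is the intersection of the nested discs in the first case, and $g(0)$ in the second. Since $0$ lies outside all discs, different finite or infinite words give different points in every coordinate. So $\Ga$ is $\Pi$-transverse.

The coordinate projections of $\Ga_1$ are Zariski dense. No two are related by an automorphism of $\operatorname{PSL}_2(\R)$, because the translation lengths differ. By Goursat's lemma, $\Ga_1$ is Zariski dense in $G$.

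\subsection*{Choice of parameters}
Let $P_j(s)=\sum_{\Ga_j}e^{-s\ell_0}$, and let $\delta_j>0$ be its abscissa of convergence. Since $\Ga_j$ is Anosov, $P_j(\delta_j)=\infty$ \cite{CZZ2}. Take $t_0$ so large that $\delta_1<s_0:=1/5$.

Suppose that $\Ga_j$ has been chosen, with $\delta_j<s_{j-1}\le1/5$. Choose $s_j$ with
$$\delta_j<s_j<\min\{s_{j-1},\delta_j+1/j\},\qquad P_j(s_j)>j.$$
Set $n_j=\lceil e^{\delta_jt_j}t_j^{-p'}\rceil$. Then \eqref{space} holds for large $t_j$.

For a center $y$ of level $j$, the sum of $|y-x'|^{-2\delta_j}$ over the other centers of that level is $O_j(n_j)$, because $2\delta_j\le2/5$. By \eqref{junc} and the inequality of arithmetic and geometric means, the reduced words of length $n$ in $\Delta_j$ satisfy
$$\sum e^{-\delta_j\ell_0}\le(C_jt_j^{-p'})^n,$$
where $C_j$ does not depend on $t_j$. Such a word has $\ell_0\ll nt_j$ and $N(\mu)\ll nt_j$, and $N(\mu)\ll1$ if $n=1$. Let $\omega_1=(1+\ell_0)^p$ and $\omega_2=(1+N\circ\mu)^2$. For large $t_j$, we obtain
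\begin{equation}\label{ej}
\epsilon_j:=\sum_{\Delta_j\smallsetminus\{e\}}(\omega_1+\omega_2)e^{-\delta_j\ell_0}\ll_jt_j^{p-p'}+t_j^{2-2p'}.
\end{equation}

A junction between levels $i<j$ changes $\mu$ by $O(1+i)$, by \eqref{junc}. So there is $C_3\ge1$, depending only on $p$ and $r$, with the following property. For $s\le1/5$, each weight $\omega_1e^{-s\ell_0}$, $\omega_2e^{-s\ell_0}$, $e^{-s\ell_0}$ is submultiplicative at such a junction up to the factor $C_3^{1+i}$. We choose $t_j$ so large that:
\begin{itemize}
\item[(a)] $C_3^{2+2j}\epsilon_j\le2^{-j-1}$;
\item[(b)] $P_{j+1}(s_i)\le P_j(s_i)+2^{-j}$ for $1\le i\le j$;
\item[(c)] $\#\{\ga\in\Ga_j:\|\mu(\ga)-t_ju_0\|\le j\}\le n_j/j$.
\end{itemize}
Condition (a) is possible by \eqref{ej}. So is (b), because
$$P_{j+1}(s_i)\le\sum_{n\ge0}P_j(s_i)^{n+1}(C_3^{2j}\epsilon_j)^n.$$
For (c), note that the letters of $\Ga_j$ form a finite straight generating set. So Theorem \ref{equi} applies to $\Ga_j$ and $\delta_j\psi_0$, and bounds the left side by $O_j(e^{\delta_jt_j}t_j^{-q})$. This suffices since $p'<q$. Finally, (b) and $P_{j+1}(\delta_{j+1})=\infty$ give $\delta_{j+1}<s_j$, so the induction continues.

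\subsection*{Verification of the conditions}
Let $\delta$ be the critical exponent of $\Ga$ for $\ell_0$, and put $\psi=\delta\psi_0$ and $u=u_0/\delta$. By (b), $\delta_j\le\delta\le s_j$ for all $j$. Hence $\sum_\Ga e^{-\delta\ell_0}\ge P_j(s_j)>j$, and $\psi$ is divergent.

Let $\cE$ be the union of the level $0$ letters and the subgroup $\Delta=\langle\Delta_j:j\ge1\rangle$. At a junction involving a level $0$ letter, $|y-x'|$ is bounded below. So $\cE$ is a straight generating set, by \eqref{junc}. Split the elements of $\Delta$ into maximal subwords of constant level, and charge each junction to the subword of lower level. By (a), the sums of $\omega_1e^{-\ell}$ and $\omega_2e^{-\ell}$ over $\Delta$ are at most $\sum_n2^{-n}$.

Thus $|\psi|$ has a finite moment of order $p\ge1$, and (M3) holds. By Lemma \ref{kac}, (M1) holds and the drift exists. The drift is invariant under cyclic permutations, so it equals $u$.

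We have $\psi_\Ga^\Pi\le\psi$ by \eqref{gi}. The letters of level $j$ show that $\psi_\Ga^\Pi(u_0)\ge\lim\delta_j=\delta$. So $\psi$ is tangent at $u$. The limit cone is convex with nonempty interior \cite{Ben}. Averaging an interior vector over cyclic permutations shows that $u$ is interior.

\subsection*{Failure of local mixing}
Let $(\nu_1,\nu_2)$ be $(\nu,\nu_\io)$ or $(m_\Pi,m_\Pi)$, and write $\mathcal C(w)$ for the expression \eqref{unf}. Choose $F_1,F_2\ge0$ equal to $1$ on a large compact subset of $\La_\Pi^{(2)}\times V$. The supports of $\nu_1,\nu_2$ contain $\La$. So we can arrange that $H>0$ on $\La\times\La\times B$, where $B$ is a fixed closed ball containing $\mu(\ga)-t_ju_0$ for all $j$ and all letters $\ga$ of level $j$.

Put $w_j=t_ju_0$. All terms $I_\ga$ are nonnegative. By Lemma \ref{corr}, the letters of level $j$ give
$$\mathcal C(w_j)\gg n_je^{-\delta t_j}.$$
Let $R$ be as in Lemma \ref{corr}, and fix $R'>R\|\psi_0\|+C_2$. By \eqref{gap}, only elements of $\Ga_j$ contribute to $\mathcal C(w_j-R'u_0)$. By (c), for large $j$,
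$$\mathcal C(w_j-R'u_0)\ll n_je^{-\delta t_j}/j.$$
So the ratio of these two correlations tends to $0$.

Up to a constant factor, $\mathcal C(w-R'u_0)$ is the correlation at $w$ of the pair $(f_1(\,\cdot\,a_{-R'u_0}),f_2)$. If \eqref{bms} or \eqref{haar} held at $v=0$ for some $\Psi$ and some $J(0)>0$, the ratio would therefore have a positive limit. This contradiction proves Theorem \ref{sharp}.\qed

\end{document}
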